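\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Orb}{\mathcal O}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\title[Isolated singularities in Heisenberg groups]
{Isolated singularities of perimeter minimizers in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{53C17, 49Q20}
\keywords{Sub-Riemannian perimeter, Heisenberg group, minimal cone, Bernstein problem}

\begin{document}

\begin{abstract}
In the Heisenberg group $\HH^n$, with $n\ge8$ even, we construct a perimeter
minimizing cone that is smooth and non-characteristic away from its vertex, and a
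smooth entire minimizer inside it. Neither set is monotone along any invariant
vector field, so neither is a subgraph or a vertical cylinder. The threshold $n=8$ is
sharp among cones of the same type. For large $n$ of either parity, we obtain isolated
singularities of arbitrarily many topological types.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper constructs a counterpart of the Simons cone in the Heisenberg groups
$\HH^n=\CC^n\times\R$, one that involves the vertical coordinate $t$ in an essential
way. Background on the Bernstein problem in these groups can be found in~\cite{SCV}.

In $\HH^1$, stable entire intrinsic graphs are vertical planes. This was shown for
$C^2$ functions in~\cite{BASCV}, for $C^1$ functions in~\cite{GR}, for Lipschitz
functions in~\cite{NSC}, and for a class of Sobolev functions by Nicolussi Golo, Serra
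Cassano and Vedovato~\cite{NSCV}, who point out how little was known for $n\ge2$.
Giovannardi and Verzellesi~\cite{GV} have since found non-flat smooth entire minimizing
intrinsic graphs for every $n\ge2$.

The entire minimizers in the literature known to us have a common feature. Some are
vertical cylinders over Euclidean minimizers, like the examples of~\cite{BASCV}.
Others are subgraphs in the direction of $t$, like those of \cite{GV,MSCV,NR,Ritore}.
In all cases, the indicator function is monotone in $t$. The singular points of a
cylinder come in whole vertical lines, and the boundary of a continuous subgraph is a
topological manifold. It is natural to ask whether this monotonicity is the form of
Bernstein's theorem that holds in Heisenberg groups. We show that it is not.

Let $n=2m$, write $z=(z_1,z_2)\in\CC^m\times\CC^m$, and set
$Z=\{z_1=0\}\cup\{z_2=0\}\subset\HH^n$. A \emph{cone} is a set invariant under the
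dilations $(z,t)\mapsto(\lambda z,\lambda^2t)$. A set is \emph{nontrivial} if both it
and its complement have positive measure.

\begin{thm}[A minimizing cone with an isolated singularity]\label{thmA}
Let $n=2m$. There is a nontrivial $U(m)\times U(m)$-invariant perimeter minimizing
cone $C\subset\HH^n$ with $\partial C\cap Z=\{0\}$ if and only if $n\ge8$.
For $n\ge8$, the cone can be chosen with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\partial C\setminus\{0\}$ is a smooth non-characteristic hypersurface
diffeomorphic to $\R\times\Sph^1\times\Sph^{n-1}\times\Sph^{n-1}$, and
$C\subset\{|t|\le|z|^2/10\}$.
\item $C$ contains a nontrivial entire perimeter minimizer $E$ whose boundary is smooth
and non-characteristic everywhere.
\item Neither $C$ nor $E$ is monotone along any nonzero left-invariant or
right-invariant vector field.
\end{enumerate}
\end{thm}

Minimality is meant against all competitors, symmetric or not. By (i), $\partial C$
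fails to be a topological manifold at exactly one point. By (ii) and (iii), the failure
of monotonicity is caused neither by singular points nor by characteristic points. The
proof of Theorem~\ref{thmA} is completed in Section~\ref{sec:smooth}.

The circle in (i) is the simplest of a family of possible cross-sections. A closed
connected embedded hypersurface $M\subset\R^k$, with outer normal $\nu$ and second
fundamental form $A$, is a \emph{self-shrinker} if $\dv_M\nu=\langle x,\nu\rangle$. We
call it \emph{nondegenerate} if the kernel of
\[
L=\Delta_M-\langle x,\nabla_M\,\cdot\,\rangle+|A|^2+1
\]
consists only of the functions $\langle Bx,\nu\rangle$ with $B\in\mathfrak{so}(k)$.

\begin{thm}[Cones from self-shrinkers]\label{thmB}
Let $M\subset\R^k$, $k\ge2$, be a nondegenerate self-shrinker. Let $n$ be large enough,
and write $n=m_1+\dots+m_k$ with $|m_i-n/k|<1$. Then $\HH^n$ contains a perimeter
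minimizing cone $C$ such that $\partial C\setminus\{0\}$ is smooth, non-characteristic
and diffeomorphic to
\[
\R\times M\times\Sph^{2m_1-1}\times\dots\times\Sph^{2m_k-1}.
\]
The cone is not monotone along any nonzero left-invariant or right-invariant vector
field. In particular, the number of topological types of isolated singularities of
minimizers in $\HH^n$ tends to infinity with $n$.
\end{thm}

Several Euclidean ideas enter the proofs. We pass to the orbit space as in
Hsiang--Lawson~\cite{HL}. We then use $|z|^2$ as a coordinate, in the spirit of the
change of variables of Monti--Morbidelli~\cite{MM} for the Grushin plane. In the setting
of Theorem~\ref{thmA}, this turns the sub-Riemannian perimeter into a weighted Euclidean
perimeter in a half-space of $\R^3$, close to the one studied by Dierkes~\cite{Dierkes}.
The weight has no rotational symmetry, and the cone is found by a fixed point argument.
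It is a relative of the cones of Simons~\cite{Simons,BDG} and Lawson~\cite{Lawson}, and
of the cones over the hypertori of Carlotto--Schulz~\cite{CS}. We prove minimality by
adapting Lawlor's curvature criterion~\cite{Lawlor}, in the language of
subcalibrations~\cite{DPP}. The smooth minimizer is obtained by the scheme of
Hardt--Simon~\cite{HS}.

The ``only if'' part of Theorem~\ref{thmA} concerns only the stated class of cones. We
do not determine the least $n$ for which some entire minimizer in $\HH^n$ is not
monotone in $t$. Nor do we settle the Bernstein problem for intrinsic Lipschitz graphs
when $n\ge2$.

\subsection*{Plan of the paper}
Section~\ref{sec:prelim} fixes the notation and collects three general lemmas.
Section~\ref{sec:orbit} describes the orbit space and gives a criterion for minimality.
In Section~\ref{sec:first} we solve the equation given by the first variation.
Section~\ref{sec:second} proves instability for $n\le6$ and minimality for $n\ge8$.
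Section~\ref{sec:examples} contains the smooth minimizer and the cones of
Theorem~\ref{thmB}. A numerical inequality is checked in Appendix~\ref{app}.

\section{Preliminaries and notation}\label{sec:prelim}

We write the points of $\HH^n$ as $(z,t)$ with $z=x+iy\in\CC^n$, and we use the group law
\[
(z,t)\cdot(z',t')
=\Big(z+z',\ t+t'+\tfrac12\big(\langle x,y'\rangle-\langle x',y\rangle\big)\Big).
\]
The left-invariant fields
\[
X_j=\partial_{x_j}-\tfrac{y_j}2\partial_t,\qquad
Y_j=\partial_{y_j}+\tfrac{x_j}2\partial_t
\]
form an orthonormal horizontal frame, and $\nabla_H$ is the horizontal gradient. We put
\[
\varrho=\sqrt{|z|^4+16t^2},
\]
which is the square of the Kor\'anyi gauge. The group $U(n)$ acts on the variable $z$ by
isometric automorphisms. A hypersurface is \emph{non-characteristic} if its tangent
space is nowhere equal to the horizontal space.

The \emph{perimeter} of a measurable set $E$ in an open set $\Omega$ is
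\[
P(E;\Omega)=\sup\Big\{\int_E\dv V\ :\ V\in C^1_c(\Omega)\text{ horizontal},\ |V|\le1\Big\}.
\]
If it is locally finite, it defines a Radon measure $P_E$, and $\partial E$ denotes the
support of $P_E$. Such a set is a \emph{minimizer in $\Omega$} if
$P(E;\Omega')\le P(F;\Omega')$ whenever $E\triangle F\Subset\Omega'\Subset\Omega$. If
$\Omega=\HH^n$, we call it an \emph{entire minimizer}, or say that it is \emph{perimeter
minimizing}. A set $E$ is \emph{monotone} along a vector field $V$ if $V1_E\ge0$ in the
sense of distributions.

We use the standard facts on horizontal $BV$ functions: lower semicontinuity, smooth
approximation, the coarea formula and compactness in $L^1_{\rm loc}$;
see~\cite{FSSC,GN}. The first two give
\begin{equation}\label{eq:submod}
P(E\cap F;\Omega)+P(E\cup F;\Omega)\le P(E;\Omega)+P(F;\Omega).
\end{equation}

\begin{lemma}[Subcalibration]\label{lem:subcal}
Let $Z\subset\HH^n$ be closed and null for the Euclidean measure $\mathcal H^{2n}$. Let
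$E$ have locally finite Euclidean perimeter, with $\partial E\setminus Z$ smooth and
non-characteristic. Let $V$ be a horizontal unit field, locally Lipschitz outside $Z$,
that equals the outer horizontal unit normal on $\partial E\setminus Z$. Suppose that
$F\triangle E\Subset\Omega\Subset\HH^n$, that $\dv V\ge0$ a.e.\ on $F\setminus E$, and
that $\dv V\le0$ a.e.\ on $E\setminus F$. Then
\[
P(F;\Omega)\ge P(E;\Omega)+\int_{F\triangle E}|\dv V|.
\]
\end{lemma}

\begin{proof}
We may assume $P(F;\Omega)<\infty$. Take $\chi\in C^\infty_c(\Omega;[0,1])$ equal to $1$
near the closure of $F\triangle E$. Since $\mathcal H^{2n}(Z)=0$, there are Lipschitz
functions $0\le\zeta_j\le1$ that vanish near $Z\cap\operatorname{spt}\chi$, tend to $1$
outside $Z$, and satisfy $\int|\nabla\zeta_j|\to0$. Integration by parts gives
\[
\int(1_F-1_E)\dv(\chi\zeta_jV)\le\int\chi\dd P_F-\int\chi\zeta_j\dd P_E .
\]
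The left-hand side equals $\int_{F\triangle E}\zeta_j|\dv V|+o(1)$. Moreover $P_E(Z)=0$,
and $P_E=P_F$ on $\{\chi\ne1\}$. Fatou's lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lem:limit}
Let $E_j$ be a minimizer in $\{\varrho<R_j\}$, with $R_j\to\infty$. Then a subsequence
converges in $L^1_{\rm loc}$ to an entire minimizer.
\end{lemma}

\begin{proof}
Let $\chi\in C^\infty_c(\HH^n;[0,1])$ and let $F$ have locally finite perimeter. By the
coarea formula, for large $j$ we can compare $1_{E_j}$ with the function
$\chi1_F+(1-\chi)1_{E_j}$. This gives
\[
\int\chi\dd P_{E_j}\le\int\chi\dd P_F+\int_{E_j\triangle F}|\nabla_H\chi| .
\]
The choice $F=\emptyset$ bounds the perimeters locally, so a subsequence converges to a
set $E$. If $F\triangle E$ is bounded and $\chi=1$ near its closure, the last integral
tends to zero. Lower semicontinuity then gives $\int\chi\dd P_E\le\int\chi\dd P_F$.
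\end{proof}

\begin{lemma}\label{lem:mono}
Let $E\subset\{|t|\le c|z|^2\}$ have positive measure and be invariant under the
rotations $z\mapsto e^{i\theta}z$. Then $E$ is not monotone along any nonzero
left-invariant or right-invariant vector field.
\end{lemma}

\begin{proof}
The vertical sections of $E$ are bounded and $E$ has positive measure. Hence $E$ is
monotone along neither $\partial_t$ nor $-\partial_t$. For $v\in\CC^n$, let $V_v$ be the
left-invariant (respectively, right-invariant) field with value $(v,0)$ at the origin.
Suppose that $E$ is monotone along $V_v+a\partial_t$. By rotation, it is monotone along
$V_{e^{i\theta}v}+a\partial_t$ for every $\theta$. Adding the cases $\theta=0$ and
$\theta=\pi$, we get $a=0$. It follows that $V_v1_E=V_{iv}1_E=0$. Since
$[V_v,V_{iv}]=\pm|v|^2\partial_t$, we conclude that $v=0$.
\end{proof}

\section{The perimeter on the orbit space}\label{sec:orbit}

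\subsection{A weighted Riemannian cone}
Let $n=m_1+\dots+m_k$ and $z=(z_1,\dots,z_k)$ with $z_i\in\CC^{m_i}$. Put
$G=U(m_1)\times\dots\times U(m_k)$ and $Z=\bigcup_i\{z_i=0\}$. On the orbit space
$\Orb=(\HH^n\setminus Z)/G$, with projection $\pi$, we use the coordinates
\[
\sigma=|z|^2,\qquad \tau=4t,\qquad
\omega=\frac{(|z_1|,\dots,|z_k|)}{|z|}\in\Sph^{k-1}.
\]
We endow $\Orb$ with the metric and the weight
\begin{equation}\label{eq:gw}
g=\mathrm d\sigma^2+\mathrm d\tau^2+4\sigma^2\mathrm d\omega^2,\qquad
w=\sigma^{q}\prod_i\omega_i^{2m_i-1},\qquad q=n-k+\tfrac12 .
\end{equation}
Set $(\sigma,\tau)=\varrho(\cos\vartheta,\sin\vartheta)$. Then $(\Orb,g)$ is the
Riemannian cone over $N=\{\varrho=1\}$, whose metric is
$g_N=\mathrm d\vartheta^2+4\cos^2\vartheta\dd\omega^2$. The dilations of $\HH^n$ become
the homotheties of this cone.

We write $P_w$ for the perimeter of $(\Orb,g)$ with weight $w$, and
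$\dv_wY=w^{-1}\dv_g(wY)$. Since $\dim N=k$ and $w$ is homogeneous of degree $q$,
\begin{equation}\label{eq:radial}
\dv_w\partial_\varrho=\frac{k+q}\varrho=\frac{n+1/2}{\varrho}.
\end{equation}

\begin{lemma}\label{lem:red}
There is a constant $c>0$ such that $P(\pi^{-1}F;\pi^{-1}O)=c\,P_w(F;O)$ for all
measurable $F\subset\Orb$ and all open $O\subset\Orb$. Smooth hypersurfaces of $\Orb$
lift to smooth non-characteristic hypersurfaces. Each locally Lipschitz vector field $Y$
on $\Orb$ has a horizontal lift $\hat Y$ with
\[
|\hat Y|=|Y|_g,\qquad \dv\hat Y=2\sqrt\sigma\,\dv_wY,
\]
and unit normals lift to horizontal unit normals.
\end{lemma}

\begin{proof}
Let $U$ be a smooth $G$-invariant function. It is invariant under
$z\mapsto e^{i\theta}z$, so the mixed term in $|\nabla_HU|^2$ vanishes and
\begin{equation}\label{eq:grad}
|\nabla_HU|^2=|\nabla_zU|^2+\tfrac14|z|^2U_t^2
=4\sigma U_\sigma^2+\sigma^{-1}|\nabla_\omega U|^2+4\sigma U_\tau^2
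=4\sigma|\nabla_gU|^2 .
\end{equation}
This proves the assertion on hypersurfaces. The push-forward of Lebesgue measure is a
multiple of $\sigma^{n-1}\prod\omega_i^{2m_i-1}\dd\sigma\dd\tau\dd\omega$, while
$\mathrm dv_g=(2\sigma)^{k-1}\dd\sigma\dd\tau\dd\omega$. So the push-forward equals
$c\,w\dd v_g/(2\sqrt\sigma)$ for some $c>0$, and
\[
\int|\nabla_HU|=c\int|\nabla_gU|\,w\dd v_g .
\]
The two perimeters are the relaxations of these integrals. They agree because averaging
a smooth approximation over $G$ does not increase its total variation.

Locally, write $Y=\sum a_j\nabla_gU_j$, and set
$\hat Y=(2\sqrt\sigma)^{-1}\sum a_j\nabla_HU_j$. By~\eqref{eq:grad}, this lift is well
defined, preserves lengths and normals, and satisfies $\hat YU=2\sqrt\sigma\,YU$. The
function $\dv\hat Y$ is $G$-invariant, and we compute it by integrating the last identity
for compactly supported $U$.
\end{proof}

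\subsection{A criterion for minimality}
Let $D\Subset N$ be a nonempty open set with smooth boundary $\Gamma$. Let
$K\subset\Orb$ be the cone over $D$, and put $C=\pi^{-1}K$. Assume that the normal
exponential map embeds $\Gamma\times[-\ell,\ell]$ in $N$. On its image, let $s$ be the
normal coordinate, positive outside $\overline D$, and let
\[
H_w=\Delta_Ns+\partial_s\log w
\]
be the weighted mean curvature of the level sets of $s$.

\begin{proposition}\label{prop:crit}
Let $\gamma:[-\ell,\ell]\to[-\frac\pi2,\frac\pi2]$ be an odd increasing bijection of
class $C^1$. Suppose that
\begin{equation}\label{eq:crit}
\gamma'(s)-H_w\cot\gamma(s)<n+\tfrac12\qquad\text{wherever }0<|s|<\ell .
\end{equation}
Then $C$ is perimeter minimizing. Moreover $P(F;\Omega)>P(C;\Omega)$ whenever
$F\triangle C\Subset\Omega\Subset\HH^n$ and $F\triangle C$ has positive measure.
\end{proposition}

\begin{proof}
On the cone over $\{|s|\le\ell\}$, define
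\[
Y=\cos\gamma(s)\,\varrho^{-1}\partial_s+\sin\gamma(s)\,\partial_\varrho .
\]
Extend $Y$ by $-\partial_\varrho$ on the rest of $K$, and by $\partial_\varrho$ on the
rest of $\Orb\setminus K$. This is a locally Lipschitz unit field, equal to the outer
normal on $\partial K$. By~\eqref{eq:radial}, where $|s|<\ell$ we have
\[
\varrho\,\dv_wY=H_w\cos\gamma-\gamma'\sin\gamma+(n+\tfrac12)\sin\gamma ,
\]
which has the sign of $s$ by~\eqref{eq:crit}. Elsewhere
$\varrho\,\dv_wY=\pm(n+\frac12)$. So $\dv\hat Y<0$ a.e.\ in $C$ and $\dv\hat Y>0$ a.e.\
outside $C$.

The set $Z$ has codimension at least two. The set $C$ has locally finite Euclidean
perimeter, as one sees by summing over dyadic shells. We conclude by applying
Lemma~\ref{lem:subcal} with $V=\hat Y$.
\end{proof}

\subsection{Two equal blocks}
From here to the end of Section~\ref{sec:smooth}, we take $k=2$ and $m_1=m_2=m$. The map
\[
\xi=(\xi_1,\xi_2,\xi_3)=\big(2|z_1||z_2|,\ |z_1|^2-|z_2|^2,\ 4t\big)
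\]
doubles the angle of $\omega$. It is therefore an isometry from $(\Orb,g)$ onto the
Euclidean half-space $\{\xi_1>0\}$. We have $\varrho=|\xi|$, the manifold $N$ is an open
hemisphere and, up to a constant factor,
\begin{equation}\label{eq:w}
w=\xi_1^{\,p}\,\sigma^{-1/2},\qquad \sigma=\sqrt{\xi_1^2+\xi_2^2},\qquad p=n-1 .
\end{equation}
A surface with unit normal $\nu$ and mean curvature $H=\dv\nu$ is stationary for $P_w$
if and only if
\begin{equation}\label{eq:stat}
H+\langle\nabla\log w,\nu\rangle=0 .
\end{equation}

\section{A solution of the first variation equation}\label{sec:first}

Let $h(\varphi)$ be a smooth positive $2\pi$-periodic function with $h+h''>0$. It is the
support function of a bounded open convex set $K_0\subset\R^2$. The boundary point of
$K_0$ with outer normal $(\cos\varphi,\sin\varphi)$ is
\[
(a,b)=(h\cos\varphi-h'\sin\varphi,\ h\sin\varphi+h'\cos\varphi),
\]
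and the radius of curvature there is $h+h''$. Let $K$ be the cone over $\{1\}\times K_0$,
and put
\[
\eta=\frac{h'^2}{1+h^2},\qquad
\epsilon=\frac{\sin^2\varphi+(h'/h)\sin\varphi\cos\varphi}{2p(1+a^2)} .
\]
At the point $\xi=(1,a,b)\in\partial K$ we have $|\xi|^2=(1+h^2)(1+\eta)$, and the outer
normal is
\[
\nu=\frac{(-h,\cos\varphi,\sin\varphi)}{\sqrt{1+h^2}} .
\]
Consider the unit tangent vector $(0,-\sin\varphi,\cos\varphi)$. The second fundamental
form takes the value $(h+h'')^{-1}(1+h^2)^{-1/2}$ on it, and its component orthogonal to
$\xi$ has squared length $(1+\eta)^{-1}$. Using also $h-a\cos\varphi=b\sin\varphi$, we find
\[
H=\frac{1+\eta}{(h+h'')\sqrt{1+h^2}},\qquad
\langle\nabla\log w,\nu\rangle=-\frac{p\,h\,(1-\epsilon)}{\sqrt{1+h^2}} .
\]
Write $h=(1+v)/\sqrt p$. Then~\eqref{eq:stat} reads
\begin{equation}\label{eq:ode}
1+v+v''=\frac{1+\eta}{(1+v)(1-\epsilon)},
\end{equation}
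or, equivalently,
\begin{equation}\label{eq:ode2}
v''+2v=f[v]:=\frac1{1+v}\Big(v^2+\frac{\eta+\epsilon}{1-\epsilon}\Big).
\end{equation}

\begin{proposition}\label{prop:exist}
If $p\ge7$, then~\eqref{eq:ode} has a smooth $\pi$-periodic solution with
\begin{equation}\label{eq:box}
-0.011\le v\le0.0495,\qquad |v'|\le0.06 .
\end{equation}
\end{proposition}

\begin{proof}
Let $f$ be continuous and $\pi$-periodic, and put $\alpha=\pi/\sqrt2$. The $\pi$-periodic
solution of $v''+2v=f$ is
\[
\mathcal Gf(\varphi)=\frac1{2\sqrt2\sin\alpha}
\int_0^\pi\cos(\sqrt2\,x-\alpha)\,f(\varphi+x)\dd x .
\]
Its derivative is given by the same formula with $\sqrt2\sin$ in place of $\cos$. We have
$\mathcal G1=\frac12$. Since $\sin\alpha=0.79569\ldots$ and $-\cos\alpha<0.606$,
\begin{align*}
\|\mathcal Gf\|_\infty&\le\frac{2-\sin\alpha}{2\sin\alpha}\|f\|_\infty\le0.757\|f\|_\infty,\\
\|(\mathcal Gf)'\|_\infty&\le\frac{1-\cos\alpha}{\sqrt2\sin\alpha}\|f\|_\infty\le1.43\|f\|_\infty .
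\end{align*}

Let $\mathcal K$ be the closed convex set of $\pi$-periodic $C^1$ functions
satisfying~\eqref{eq:box}, and let $v\in\mathcal K$. The function $f[v]$ involves only
$\varphi$, $v$ and $v'$, and it is $\pi$-periodic. For every $c\in\R$, the number
$\sin^2\varphi+c\sin\varphi\cos\varphi$ lies in $[-c^2/4,\,1+c^2/4]$. For
$c=v'/(1+v)$ we have $c^2/4<0.001$. Hence
\begin{equation}\label{eq:etaeps}
0\le\eta\le0.00046,\qquad -0.0001\le\epsilon\le0.0715,
\end{equation}
and $(\eta+\epsilon)/(1-\epsilon)$ lies in $[-0.0001,\,0.0776]$. The function
$v\mapsto(v^2+0.0776)/(1+v)$ is convex, and it is less than $0.0786$ at both ends of the
interval in~\eqref{eq:box}. Thus $-0.0002\le f[v]\le0.0786$, that is,
$|f[v]-0.0392|\le0.0394$. It follows that
\[
|\mathcal Gf[v]-0.0196|\le0.0299,\qquad |(\mathcal Gf[v])'|\le0.057 .
\]
So the continuous map $v\mapsto\mathcal Gf[v]$ sends $\mathcal K$ into a subset of
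$\mathcal K$ that is bounded in $C^2$. By Schauder's theorem it has a fixed point, which
is smooth by~\eqref{eq:ode2}.
\end{proof}

For $n\ge8$ we fix this solution. By~\eqref{eq:ode} we have $h+h''>0$, so it defines a
convex cone $K$ with stationary boundary. We set
\[
C=\pi^{-1}K,\qquad \Gamma=\partial K\cap N .
\]
From~\eqref{eq:box} we get
\begin{equation}\label{eq:h}
h<0.4,\qquad |h'|<0.023 .
\end{equation}
In particular $|\xi_3|\le0.4\,\xi_1\le0.4\,\sigma$ on $K$, that is,
$C\subset\{|t|\le|z|^2/10\}$.

\section{Second variation and minimality}\label{sec:second}

\subsection{Instability in low dimensions}

\begin{proposition}\label{prop:unstable}
Let $n\in\{2,4,6\}$, and let $\Gamma$ be a smooth closed curve in $N$ whose cone is
stationary for $P_w$. Then the cone is unstable.
\end{proposition}

\begin{proof}
Write $w=\varrho^qe^{-\phi}$, with $q=p-\frac12$ and
$\phi=-p\log\xi_1+\frac12\log\sigma$ on $N$. Let $e$ be the unit tangent of $\Gamma$. We
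denote by $\phi_{ee}$ and $\phi_{\nu\nu}$ the components of the Hessian of $\phi$ on $N$,
and by a prime the derivative in arc length. By~\eqref{eq:stat}, the geodesic curvature
of $\Gamma$ is $\kappa=\partial_\nu\phi$. Hence $\phi''=\phi_{ee}-\kappa^2$, and
\begin{equation}\label{eq:parts}
\int_\Gamma\phi'^2e^\phi=\int_\Gamma(\kappa^2-\phi_{ee})e^\phi .
\end{equation}

Suppose that the cone is stable. The second variation of the weighted area in the
direction $\psi\nu$ is
\[
\int\Big(|\nabla\psi|^2-\big(|A|^2-\nabla^2\log w(\nu,\nu)\big)\psi^2\Big)w
=\int\Big(|\nabla\psi|^2-\frac{\kappa^2+\phi_{\nu\nu}-q}{\varrho^2}\,\psi^2\Big)w .
\]
We take $\psi=\zeta(\varrho)e^\phi$ with $\zeta\in C^\infty_c(0,\infty)$. The infimum of
$\int\zeta'^2\varrho^{q+1}\dd\varrho\big/\int\zeta^2\varrho^{q-1}\dd\varrho$ is the Hardy
constant $q^2/4$. Together with~\eqref{eq:parts}, this gives
\[
0\le\int_\Gamma\Big(\frac{q^2}4+q-\Delta_N\phi\Big)e^\phi .
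\]
Put $y=\xi_1^{-2}-1\ge0$. On the unit sphere, $\Delta\log\xi_1=-2-y$ and
$\Delta\log\sigma=-1$. So $\Delta_N\phi=q+p(1+y)$, and
\begin{equation}\label{eq:ybar}
p(1+\bar y)\le q^2/4,
\end{equation}
where $\bar y$ is the mean of $y$ on $\Gamma$ with weight $e^\phi$. This is false for
$p=1$ and for $p=3$.

For $p=5$, inequality~\eqref{eq:ybar} says that $\bar y\le1/80$. On the sphere we have
\[
|\nabla\log\sigma|^2\le|\nabla\log\xi_1|^2=y,\qquad
-\nabla^2\log\xi_1\ge g_N,\qquad
\nabla^2\log\sigma\ge-\sigma^{-2}g_N\ge-(1+y)g_N .
\]
Therefore $\kappa^2\le(11/2)^2y$ and $\phi_{ee}\ge(9-y)/2$. The left-hand side
of~\eqref{eq:parts} is nonnegative, so $\bar y\ge18/123$. This is a contradiction.
\end{proof}

\subsection{Minimality from dimension eight on}

\begin{proposition}\label{prop:min}
For every even $n\ge8$, the cone of Section~\ref{sec:first} satisfies the hypotheses of
Proposition~\ref{prop:crit}.
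\end{proposition}

\begin{proof}
Put $\lambda=\sqrt{p/7}\ge1$, and define $\ell\in(0,\frac\pi2)$ by
$\lambda\tan\ell=5/14$. For $|s|\le\ell$, set $r=\lambda\tan|s|\in[0,5/14]$.

Fix a point $\xi^0=(1,a,b)/|(1,a,b)|$ of $\Gamma$, and consider the normal geodesic
$\xi(s)=\xi^0\cos s+\nu\sin s$. The geodesic curvature $\kappa$ of $\Gamma$ at $\xi^0$ and
the number $\beta=-\nu_1/\xi^0_1$ are given by
\[
\kappa=\sqrt{p(1+\eta)}\,(1+v)(1-\epsilon),\qquad \beta=(1+v)\sqrt{(1+\eta)/p}.
\]
By~\eqref{eq:box} and~\eqref{eq:etaeps}, we have $2<\kappa\le1.05\sqrt p$ and
$0.989\le\beta\sqrt p\le1.05$. Hence
\begin{equation}\label{eq:kb}
\begin{gathered}
\kappa\le2.78\lambda,\qquad 1+\kappa^2\le8.72\lambda^2,\\
0.37\le\lambda\beta\le0.4,\qquad p(1+\beta^2)\le7\lambda^2+1.1025 .
\end{gathered}
\end{equation}

\emph{Step 1: the tubular neighborhood.}
By~\eqref{eq:h}, the angle between $\xi(s)$ and $e_1=(1,0,0)$ is at most
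$\arctan0.4+\arctan(5/14)<\pi/4$. So $\xi(s)\in N$ and $\sigma^2\ge\frac12$ at $\xi(s)$.
We have $\kappa\tan|s|\le2.78\,r<1$. Thus the parallel curves of $\Gamma$ are regular,
with positive geodesic curvature $(\kappa-\tan s)/(1+\kappa\tan s)$. Their central
projections to $\{\xi_1=1\}$ are locally convex closed curves, of rotation index one by
continuity. They are therefore simple. As they move with nonzero normal speed, they are
strictly nested. So the normal exponential map is an embedding for $|s|\le\ell$.

\emph{Step 2: the factor $\sigma^{-1/2}$.}
Along the geodesic, $\sigma^2=1-\xi_3^2$ and $\xi_3''=-\xi_3$. Hence
$(\log\sigma)''\le(\xi_3^2-\xi_3'^2)/\sigma^2$. Moreover
\[
\xi_3^2-\xi_3'^2=\cos2s\,\big((\xi^0_3)^2-\nu_3^2+2\xi^0_3\nu_3\tan2s\big).
\]
Let $x=|\nu_3|$. By~\eqref{eq:h} we have $|\xi_3^0|\le0.4x+0.023$. Also
$|\tan2s|\le0.82$. So the expression in brackets is at most
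\[
-0.184x^2+0.0562x+0.00053<0.005 .
\]
We conclude that $(\log\sigma)''\le0.01$.

\emph{Step 3: the weighted curvature.}
Since $\xi_1(s)=\xi_1^0(\cos s-\beta\sin s)$,
\[
H_w(s)=\frac{\kappa-\tan s}{1+\kappa\tan s}
-p\,\frac{\beta+\tan s}{1-\beta\tan s}-\tfrac12(\log\sigma)'(s).
\]
Stationarity means that $H_w(0)=0$. Subtracting this value and using Step 2, we obtain
\begin{equation}\label{eq:Hw}
-\operatorname{sgn}(s)H_w(s)\le\tan|s|\,
\Big(\frac{1+\kappa^2}{1+\kappa\tan s}+\frac{p(1+\beta^2)}{1-\beta\tan s}+0.005\Big).
\end{equation}
We claim that, for $0<|s|<\ell$,
\begin{equation}\label{eq:B}
-\operatorname{sgn}(s)H_w(s)\le\lambda\,r\,B(r),\qquad
B(r):=\frac{8.72}{1-2.8r}+8.11-2.6r .
\end{equation}
Let $s<0$. By~\eqref{eq:kb}, the first fraction in~\eqref{eq:Hw} is at most
$8.72\lambda^2/(1-2.8r)$. The second one, divided by $\lambda^2$, is at most
\[
\frac{7+1.1025\lambda^{-2}}{1+0.37\,r\lambda^{-2}}\le\frac{8.1025}{1+0.37r}\le8.1025-2.6r .
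\]
Here we used that the first quotient is increasing in $\lambda^{-2}$, because
$7\cdot0.37\,r<1.1025$. This proves~\eqref{eq:B} for $s<0$. For $s>0$, the bracket
in~\eqref{eq:Hw}, divided by $\lambda^2$, is at most
\[
8.72+\frac{8.1025}{1-0.4r}+0.005\le16.83+3.8r\le B(r).
\]

\emph{Step 4: the angle $\gamma$.}
Let $Q(r)=(1-2.8r)(1+3.3r)$, which vanishes at $r=5/14$. Define the odd function $\gamma$ by
\[
\cot\gamma(s)=\frac{Q(r)}{5.3\,r}\qquad\text{for }0<s\le\ell .
\]
Then $\gamma(\ell)=\pi/2$, and
\[
0<\gamma'(s)=\lambda(1+\tan^2s)\,\frac{5.3\,(1+9.24r^2)}{Q^2+28.09r^2}.
\]
By~\eqref{eq:B} and Lemma~\ref{lem:poly},
\[
\gamma'-H_w\cot\gamma
\le\lambda\Big(\frac{5.3\,(1+r^2)(1+9.24r^2)}{Q^2+28.09r^2}+\frac{QB}{5.3}\Big)<8.5\lambda .
\]
Finally, $8.5\lambda\le7\lambda^2+1.5=n+\frac12$, because $\lambda\ge1$. This
proves~\eqref{eq:crit}.
\end{proof}

\section{Examples}\label{sec:examples}

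\subsection{A smooth entire minimizer that is not monotone}\label{sec:smooth}
On the half-space $\Orb\subset\R^3$, the functional $P_w$ is the perimeter of the smooth
Riemannian metric $w\,g$. We use two classical facts on perimeter minimizers in a smooth
Riemannian three-manifold; see~\cite{Simon}. First, their boundaries are smooth embedded
surfaces. Second, they fill a definite fraction of every small ball centered at a
boundary point, uniformly for centers in a compact set. By Lemma~\ref{lem:red}, these
facts apply to the projection of every $G$-invariant minimizer.

\begin{proposition}\label{prop:smooth}
For every even $n\ge8$, the cone $C$ contains a nontrivial $G$-invariant entire minimizer
with smooth non-characteristic boundary.
\end{proposition}

\begin{proof}
For $\delta>0$, set $C_\delta=\pi^{-1}(K+\delta e_1)\subset C$. Extend the normal $\nu$
of $\partial K$ to a unit field $Y$ on $\Orb\setminus\{\xi_2=\xi_3=0\}$ that does not
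depend on $\xi_1$. Then $Y$ is the outer normal of every translate $K+\delta e_1$.

We claim that $\dv_wY>0$ in $K$. By homogeneity, it is enough to consider the half-lines
$\{(\xi_1,a,b):\xi_1\ge1\}$. On such a half-line, $\dv Y=H$ is constant, and $\dv_wY$
vanishes at $\xi_1=1$ by~\eqref{eq:stat}. The Euclidean Hessian of $\log\sigma$ has
operator norm $\sigma^{-2}\le\xi_1^{-2}$. Hence
\[
\partial_{\xi_1}\dv_wY\ge\frac1{\xi_1^2}\Big(\frac{p\,h}{\sqrt{1+h^2}}-\frac12\Big)>0,
\]
which proves the claim.

Let $\Omega=\{\varrho<2\}$. We minimize $P(F;\Omega)$ among the sets $F$ that agree with
$C_\delta$ on $\{\varrho>1\}$. Let $E_\delta$ be a minimizer of least volume in $\Omega$.
By~\eqref{eq:submod}, it is contained in every other minimizer. It is therefore unique,
and $G$-invariant.

Next, $E_\delta\subset C_\delta$. Indeed, the minimality of $C$ gives
$P(E_\delta\cup C;\Omega)\ge P(C;\Omega)$. By~\eqref{eq:submod}, the set $E_\delta\cap C$
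is then a minimizer, so $E_\delta\subset C$. Now we apply Lemma~\ref{lem:subcal} to
$C_\delta$ and $\hat Y$, with exceptional set $Z\cup\{|z_1|=|z_2|,\ t=0\}$. It gives
$P(E_\delta\cup C_\delta;\Omega)\ge P(C_\delta;\Omega)$, and the same argument shows that
$E_\delta\subset C_\delta$.

As $\delta\to0$, we have $P(C_\delta;\Omega)\to P(C;\Omega)$ by Lemma~\ref{lem:red}. So
every limit point $F$ of the sets $E_\delta$ agrees with $C$ on $\{\varrho>1\}$ and
satisfies $P(F;\Omega)\le P(C;\Omega)$. The strict inequality in
Proposition~\ref{prop:crit} forces $F=C$. Let $d_\delta$ be the minimum of $\varrho$ on
the support of $1_{E_\delta}$. Then $d_\delta\ge\delta>0$ and $d_\delta\to0$.

We dilate $E_\delta$ so that this minimum becomes $1$. By Lemma~\ref{lem:limit}, a
sequence of the dilated sets converges to a $G$-invariant entire minimizer
$E\subset C\cap\{\varrho\ge1\}$. The projection of each dilated set has a boundary point
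in the compact set $\overline K\cap N\subset\Orb$. By the density estimate, $E$ has
positive measure. Finally, the closure of $C\cap\{\varrho\ge1\}$ does not meet $Z$. Hence
$\partial E$ is the lift of a smooth surface of $\Orb$, and Lemma~\ref{lem:red} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $n\ge8$. The cone $C$ of Section~\ref{sec:first} is minimizing by
Propositions~\ref{prop:crit} and~\ref{prop:min}. The set $\partial C\setminus\{0\}$ is the
product of the cone over $\Gamma$, without its vertex, and the orbit
$\Sph^{n-1}\times\Sph^{n-1}$. With Lemma~\ref{lem:red} and~\eqref{eq:h}, this gives (i).
Part (ii) is Proposition~\ref{prop:smooth}, and part (iii) follows from
Lemma~\ref{lem:mono}.

Conversely, let $C$ be a nontrivial invariant minimizing cone with
$\partial C\cap Z=\{0\}$. The boundary of its projection is a smooth stable cone over a
nonempty compact curve in $N$. Applying Proposition~\ref{prop:unstable} to one component
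of this curve, we get $n\ge8$.
\end{proof}

\subsection{Cones from self-shrinkers}
We return to an arbitrary number $k$ of blocks.

\begin{proof}[Proof of Theorem~\ref{thmB}]
The manifold $(N,g_N)$ does not depend on $n$. By~\eqref{eq:gw}, on $N$ we have
$-\log w=n\phi_0+\phi_1$, where
\[
\phi_0=-\log\cos\vartheta-\frac2k\sum_i\log\omega_i
\]
and $\phi_1$ is bounded in $C^\infty_{\rm loc}$ uniformly in $n$. Let $o\in N$ be the
point with $\vartheta=0$ and $\omega_i=k^{-1/2}$ for all $i$. Along unit speed great
circles of $\Sph^{k-1}$ through this point, the function $\sum\log\omega_i$ has first
derivative $0$ and second derivative $-2k$. Therefore
\[
\mathrm d\phi_0(o)=0,\qquad\nabla^2\phi_0(o)=g_N .
\]
We identify a neighborhood of $o$ with a large ball of $\R^k$, using normal coordinates
for the metric $n\,g_N$. As $n\to\infty$, this metric converges to the Euclidean one and
$w/w(o)$ converges to $e^{-|x|^2/2}$, smoothly on compact sets.

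Self-shrinkers are the critical points of the limiting weighted area. We perturb $M$ by a
standard Lyapunov--Schmidt reduction; compare~\cite{White}. For $R\in O(k)$ and small
$f\in C^{2,1/2}(M)$, let $\mathcal A_n(R,f)$ be the area of $R\{x+f(x)\nu(x):x\in M\}$ for
the metric $n\,g_N$ and the weight $w/w(o)$. Let $\mathcal E_n(R,f)\in C^{0,1/2}(M)$ be its
gradient in $f$, for the scalar product of $L^2(M,e^{-|x|^2/2})$. The limit
$\mathcal E_\infty$ does not depend on $R$, vanishes at $f=0$, and has linearization $-L$
there.

By the implicit function theorem and elliptic regularity, for large $n$ there are
functions $f_n(R)\perp\ker L$ such that
\[
e_n(R):=\mathcal E_n(R,f_n(R))\in\ker L,\qquad f_n\to0\ \text{ in }C^\infty(O(k)\times M).
\]
Choose $R$ to maximize $\mathcal A_n(R,f_n(R))$, and vary it along the path
$R\exp(\theta B)$, with $B\in\mathfrak{so}(k)$. We write the resulting hypersurfaces as
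normal graphs over $RM$. The graph function has velocity $\langle Bx,\nu\rangle+o(1)|B|$
at $\theta=0$, as $n\to\infty$. By maximality, $e_n(R)$ is orthogonal to this velocity.
By nondegeneracy, we can take $B$ with $\langle Bx,\nu\rangle=e_n(R)$ and
$|B|\le c\|e_n(R)\|$. Hence $e_n(R)=0$ for large $n$.

We have found a hypersurface $\Gamma\subset N$, diffeomorphic to $M$, with zero weighted
mean curvature. It bounds a small domain $D$ near $o$. In the rescaled coordinates,
$\Gamma$ is smoothly close to $RM$. So it has a tubular neighborhood of fixed width, on
which the weighted mean curvature of the parallel hypersurfaces is bounded by a fixed
multiple of the distance. Scaling back to $g_N$, we obtain constants $c_0,c_1>0$,
independent of $n$, such that the normal exponential map is an embedding for
$|s|\le c_0/\sqrt n$ and
\[
|H_w|\le c_1n|s|
\]
there. Take $\ell=\pi/n$ and $\gamma(s)=ns/2$. For large $n$ we have
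$\ell\le c_0/\sqrt n$ and
\[
\gamma'-H_w\cot\gamma\le\frac n2+2c_1<n+\frac12 .
\]
By Proposition~\ref{prop:crit}, the lift $C$ of the cone over $D$ is minimizing. Its
other properties follow from Lemmas~\ref{lem:red} and~\ref{lem:mono}.

For the last assertion, let $M$ be the sphere of radius $\sqrt{k-1}$. Then
$L=\Delta_M+2$. The eigenvalues of $-\Delta_M$ are $0,\ 1,\ 2k/(k-1),\dots$, so
$\ker L=0$. The hypersurface $\partial C\cap\{\varrho=1\}$ is a product of $k+1$ spheres,
and its total Betti number is $2^{k+1}$. Thus different values of $k$ give different
local homology at the vertex. Any finite number of these values occur together once $n$
is large.
\end{proof}

\appendix
\section{Verification of the numerical inequality}\label{app}

Recall that $Q(r)=(1-2.8r)(1+3.3r)$, and that $B$ is defined in~\eqref{eq:B}.

\begin{lemma}\label{lem:poly}
For $0\le r<5/14$,
\[
\frac{5.3\,(1+r^2)(1+9.24r^2)}{Q^2+28.09r^2}+\frac{QB}{5.3}<8.5 .
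\]
\end{lemma}

\begin{proof}
The claim is equivalent to the positivity of
\[
\Pi=(45.05-QB)(Q^2+28.09r^2)-28.09\,(1+r^2)(1+9.24r^2).
\]
We have the exact expansions
\begin{align*}
45.05-QB&=28.22-30.231\,r+76.2364\,r^2-24.024\,r^3,\\
Q^2+28.09r^2&=1+r+9.86\,r^2-9.24\,r^3+85.3776\,r^4 .
\end{align*}
Multiplying out and rounding each coefficient down, we obtain
\begin{align*}
\Pi&\ge0.13-2.02r+36r^2-507r^3+3156r^4-3523r^5+6730r^6-2052r^7\\
&=(0.13-2.02r+10r^2)+r^2(26-507r+2600r^2)\\
&\qquad+r^4(556-3523r+5990r^2)+r^6(740-2052r).
\end{align*}
The three quadratic polynomials have negative discriminants, and $740-2052r>0$ for
$r\le5/14$. Hence $\Pi>0$.
\end{proof}

\end{document}
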